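\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\spec}{Spec}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{question}{Question}

\begin{document}

\title{Irreducible principal bundles over the affine plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-trivial anisotropic semi-simple group over a field $k$. Raghunathan constructed non-constant principal $G$-bundles over $\A^2_k$ under a rationality hypothesis on $G$. We construct such bundles for every $G$ and every $k$, infinitely many even up to automorphisms of the plane. We show that a reductive group has a generically trivial bundle over $\A^n_k$, $n\ge2$, with no reduction to a proper subgroup scheme if and only if it is semi-simple and anisotropic over the perfect closure of $k$. We also prove converses to the Bass--Quillen theorem for principal bundles.
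\end{abstract}

\maketitle

\section{Introduction}
By the theorem of Quillen and Suslin~\cite{Qui,Sus}, an affine space over a field carries no non-trivial principal $GL(n)$-bundles. Other structure groups behave differently. In 1971 Ojanguren and Sridharan~\cite{OS} found a non-free projective module over $D[x,y]$ for every non-commutative division ring $D$, and Parimala~\cite{Par} later found quadratic spaces over $\mathbb R[x,y]$ not extended from $\mathbb R$.

The groups behind these examples are anisotropic. Call a reductive $k$-group $G$ \emph{totally isotropic} if every $k$-simple factor of its adjoint group contains $\Gm$. In 1989 Raghunathan~\cite{Rag} showed that for such $G$ all generically trivial $G$-bundles over $\A^n_k$ are trivial (see Proposition~\ref{pr:known}). Over the affine line this holds for every reductive group, so the first place where isotropy can matter is the plane.

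\begin{question}\label{q:exist}
Assume that $G$ is not totally isotropic. Is there a non-trivial generically trivial $G$-bundle over $\A^2_k$?
\end{question}

Raghunathan~\cite[Thm.~B]{Rag} produced infinitely many non-constant bundles over $\A^2_k$ for an anisotropic absolutely almost simple group $G$, not of type $F_4$ or $G_2$, under the following hypothesis (we follow the summary in~\cite[Sect.~4]{BS}): some group centrally isogenous to $G$ is a normal subgroup, with torus quotient, of a reductive group that is a $k$-rational variety. The hypothesis holds for the classical groups. Bundles of types $G_2$ and $F_4$ were then obtained from octonion and Albert algebras in~\cite{KPS2,PSuT,PSrT}. To the best of our knowledge, Question~\ref{q:exist} has remained open for general groups of types $E_6$, $E_7$, $E_8$, and trialitarian $D_4$.

Balwe and Sawant~\cite{BS} proved for all $G$ as in Question~\ref{q:exist} that homotopy invariance of Nisnevich locally trivial $G$-bundles fails over \emph{some} smooth affine $k$-scheme; see~\cite{BHS} for imperfect fields. Their argument does not exhibit the scheme or the bundle.

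A bundle as in Question~\ref{q:exist} may be induced from a small subgroup of $G$. On the other hand, the $F_4$-bundles of~\cite{PSrT} have no reduction to a proper connected reductive subgroup. This leads to a finer question.

\begin{question}\label{q:irred}
For which $G$ is there a generically trivial $G$-bundle over $\A^n_k$ that cannot be reduced to any proper subgroup?
\end{question}

We will see that the answer to Question~\ref{q:exist} is always positive (Corollary~\ref{cor:Serre}), and we answer Question~\ref{q:irred} for all reductive groups over all fields (Theorem~\ref{th:irred}). The proofs use neither rationality properties of $G$ nor the classification of simple groups.

\subsection{Modifications along lines}
Choose a closed point $z$ of the $x$-axis whose residue field splits $G$. We modify the trivial bundle along the line $z\times\A^1$ by a loop depending polynomially on $y$. Since $G$ is anisotropic over $k$ and over $k(x)$, a reduction of the modified bundle has to be constant away from this line. We let the loop pass through all the root subgroups as $y$ varies. Then no constant reduction to a proper subgroup extends across the line.

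The two tools are known. Rigidity of anisotropic groups was applied to bundles over affine spaces in~\cite{Rag} and~\cite{Fed}. Modifications by unipotent loops, along a divisor where the group becomes isotropic, are used in~\cite{FP,Fed} and, in connection with $R$-equivalence, in~\cite{Saw}.

\section{Main results}
\subsection{Conventions}
We denote by $k_s$ a separable closure of a field $k$ and by $k^\perf$ its perfect closure. Reductive and semi-simple groups are connected. A reductive group is \emph{anisotropic} if it does not contain $\Gm$. Tori are totally isotropic by our definition. A \emph{subgroup} is a closed $k$-subgroup scheme, not necessarily smooth or connected.

A $G$-bundle is a right fppf torsor. It is \emph{generically trivial} if it has a section over the generic point, and \emph{constant} if it is a pullback from the ground field. A \emph{reduction} of a $G$-bundle $\cE$ to a subgroup $H$ is an $H$-bundle $\cF$ with an isomorphism $\cF\times^HG\simeq\cE$; equivalently, it is a section of $\cE/H$. We call $\cE$ \emph{irreducible} if it has no reduction to a subgroup $H\ne G$.

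\subsection{Principal bundles over affine spaces}
\begin{theorem}\label{th:irred}
Let $G$ be a reductive group over a field $k$, and let $n\ge2$. There is an irreducible generically trivial $G$-bundle over $\A^n_k$ if and only if $G$ is semi-simple and anisotropic over $k^\perf$.
\end{theorem}

The existence part follows from the next theorem, which applies to all anisotropic semi-simple groups.

\begin{theorem}\label{th:family}
Let $G\ne1$ be an anisotropic semi-simple group over a field $k$. There is a family of generically trivial $G$-bundles $\cE_Z$ over $\A^2_k$, all trivial on the line $y=0$, with the following properties.
\begin{enumerate}
\item There is no reduction $\cF$ of $\cE_Z$ to a proper reductive subgroup such that $\cF$ is trivial over $\A^2_{k_s}$. In particular, $\cE_Z$ is not constant.
\item If $G$ is anisotropic over $k^\perf$, then $\cE_Z$ is irreducible.
\item Every automorphism of $\cE_Z$ is given by a $k$-point of the center of $G$.
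\item The bundles $\cE_Z$ are pairwise non-isomorphic, and there are $|k|$ of them. Their isomorphism classes lie in infinitely many orbits of the automorphism group of $\A^2_k$.
\end{enumerate}
\end{theorem}

These theorems will be proved in Sections~\ref{sect:reductions} and~\ref{sect:chern}. In characteristic zero they settle Question~\ref{q:irred} for all linear algebraic groups.

\begin{corollary}
Let $G$ be a linear algebraic group over a field $k$ of characteristic zero, and let $n\ge2$. There is an irreducible $G$-bundle over $\A^n_k$ trivial at the origin if and only if $G$ is connected, semi-simple, and anisotropic.
\end{corollary}
\begin{proof}
For sufficiency we may assume that $G\ne1$. Pull back $\cE_Z$ along a projection $\A^n_k\to\A^2_k$; a reduction of the pullback would restrict to a reduction of $\cE_Z$.

Conversely, let $\cE$ be irreducible and trivial at the origin. The finite \'etale cover $\cE/G^\circ$ is constant, because $\A^n_{k_s}$ is simply-connected. It has a $k$-point, hence a section. Thus $G$ is connected.

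Let $G=N\rtimes M$ be a Levi decomposition, with $N$ unipotent. The isomorphisms $\cE\to(\cE/N)\times^MG$ inducing the identity on $\cE/N$ form a torsor under a twisted form of $N$. This form has a filtration whose quotients are vector bundles, so the torsor is trivial over an affine scheme. Thus $\cE$ reduces to $M$, and $G$ is reductive.

Set $K=k(x_1,\dots,x_{n-1})$. In characteristic zero every $G$-bundle over $\A^1_K$ is constant~\cite{RR}. Hence $\cE$ is generically trivial if its restriction to $x_n=0$ is. By induction $\cE$ is generically trivial, and Theorem~\ref{th:irred} applies.
\end{proof}

\begin{example}
Let $G$ be any anisotropic group of type $E_8$ over a perfect field $k$, and let $T\subset G$ be a maximal torus. Twisting $G$ by $\cE_Z$ gives a form of $G$ over $k[x,y]$ that is generically isomorphic to $G$. This form has no maximal torus, since its scheme of maximal tori is $\cE_Z/N_G(T)$.
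\end{example}

\subsection{A counterexample in characteristic two}
The condition on $\cF$ in Theorem~\ref{th:family}(i) cannot be dropped over imperfect fields.

\begin{example}
Let $k$ have characteristic two, and let $(V,q)$ be an anisotropic quadratic space of dimension $2m+1\ge5$ whose polar form has one-dimensional radical $ke$. For instance, take $k=\mathbb F_2(a,b)$ and
\[
q=x_1^2+x_1x_2+x_2^2+a(x_3^2+x_3x_4+x_4^2)+bx_5^2.
\]
Write $V=ke\perp V_1\perp\dots\perp V_m$ with $\dim V_i=2$. The anisotropic group $G=SO(q)$ fixes $e$ and contains the proper semi-simple subgroup $H=\prod_iSO(ke\perp V_i)$.

The kernel $N$ of the isogeny $G\to Sp(V/ke)$ consists of the maps $v\mapsto v+\lambda(v)e$, where $\lambda$ is a linear form on $V/ke$ whose values have square zero. Decomposing $\lambda$ along the $V_i$, we see that $N\subset H$. Every $Sp(2m)$-bundle over $\A^n_k$ is generically trivial, hence trivial by Proposition~\ref{pr:known}(i). So \emph{every} $G$-bundle over $\A^n_k$ reduces to $N$, and therefore to $H$.
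\end{example}

For anisotropic groups that become isotropic over $k^\perf$, we do not determine in general whether all reductions to proper \emph{smooth} subgroups can be avoided.

\subsection{Relation to the Bass--Quillen problem}
Let $R$ be a regular ring containing a field, and let $G$ be a totally isotropic reductive $R$-group scheme. Then every generically trivial $G$-bundle over $\A^n_R$ is a pullback from $\spec R$ (see~\cite{Ces} and the references there). We prove two converses.

\begin{theorem}\label{th:BQ}\leavevmode
\begin{enumerate}
\item Let $G$ be a reductive $k$-group that is not totally isotropic. Let $X$ be any smooth connected affine $k$-scheme of positive dimension with a $k$-point. There is a non-trivial generically trivial $G$-bundle over $X\times\A^1$ that is trivial over $X\times\{0\}$. In particular, it is not a pullback from $X$.
\item Let $R$ be any integral domain, and let $G$ be a reductive $R$-group scheme whose generic fiber is not totally isotropic. There is a generically trivial $G$-bundle over $\A^2_R$ that is not a pullback from $\spec R$.
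\end{enumerate}
\end{theorem}

This theorem will be proved in Section~\ref{sect:BQ}.

\begin{corollary}\label{cor:Serre}
Let $G$ be a reductive $k$-group, and let $n\ge2$. All generically trivial $G$-bundles over $\A^n_k$ are trivial if and only if $G$ is totally isotropic.
\end{corollary}
\begin{proof}
Combine Proposition~\ref{pr:known}(i) with Theorem~\ref{th:BQ}(i) for $X=\A^{n-1}_k$.
\end{proof}

\subsection{Organization of the paper}
Section~\ref{sect:rigidity} collects the rigidity statements that we need. In Section~\ref{sect:gluing} we construct the bundles $\cE_Z$ and study sections of their associated bundles. Section~\ref{sect:reductions} deals with reductions and automorphisms. In Section~\ref{sect:chern} we tell the bundles apart, and in Section~\ref{sect:BQ} we pass to other bases.

\section{Generalities on anisotropic groups}\label{sect:rigidity}
\subsection{Recollections on bundles over affine spaces}
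\begin{proposition}\label{pr:known}
Let $G$ be a reductive group over a field $K$.
\begin{enumerate}
\item If $G$ is totally isotropic, then every generically trivial $G$-bundle over $\A^n_K$ is trivial.
\item A $G$-bundle over $\A^1_K$ that is trivial over $\A^1_{K_s}$ is constant.
\item Every generically trivial $G$-bundle over $\A^1_K$ is trivial.
\end{enumerate}
\end{proposition}
\begin{proof}
A constant generically trivial bundle is trivial, by specialization if $K$ is infinite and by Lang's theorem if $K$ is finite. Thus (i), which goes back to~\cite{Rag}, is the case $R=K$ of the theorem from~\cite{Ces} quoted before Theorem~\ref{th:BQ}. Part~(ii) is~\cite[Thm.~1.1]{RR}. For (iii), apply (i) over $K_s$ and then use (ii).
\end{proof}

\subsection{Rigidity}
A semi-simple group is anisotropic if and only if its projective scheme of proper parabolic subgroups has no rational point. The Lang--Nishimura lemma therefore gives the following.

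\begin{lemma}\label{lm:LN}
Let $G$ be an anisotropic semi-simple $k$-group, and let $X$ be a smooth connected $k$-scheme with a $k$-point. Then $G$ is anisotropic over $k(X)$.
\end{lemma}

The next statement is a form of the Bruhat--Tits--Rousseau theorem. We recall the argument of~\cite[Sect.~6]{Fed}.

\begin{lemma}\label{lm:bounded}
Let $G$ be an anisotropic semi-simple group over a field $K$. Then $G\bigl(K((t))\bigr)=G\bigl(K[[t]]\bigr)$ and $G(K[y])=G(K)$.
\end{lemma}
\begin{proof}
The set $G\bigl(K((t))\bigr)/G\bigl(K[[t]]\bigr)$ embeds into the set of $K$-points of the affine Grassmannian of $G$. By~\cite[Sect.~5.6]{Fed}, this Grassmannian has a stratification over $K$ in which every stratum other than the base point maps to the scheme of proper parabolic subgroups of $G$. Hence the base point is the only $K$-point. For the second equality take $t=1/y$, and use that $G$ is affine and $K[y]\cap K[[1/y]]=K$.
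\end{proof}

We need two analogues for homogeneous spaces.

\begin{lemma}\label{lm:tame}
Let $G$ be an anisotropic semi-simple group over a field $K$, and let $H\subset G$ be a reductive subgroup. Let $w:\A^1_K\to G/H$ be a morphism such that the corresponding reduction $\cF$ of the trivial $G$-bundle is trivial over $\A^1_{K_s}$. Then $w$ is constant.
\end{lemma}
\begin{proof}
By Proposition~\ref{pr:known}(ii), $\cF\simeq\cF_0\times\A^1_K$ for an $H$-bundle $\cF_0$ over $K$. Set $P=\cF_0\times^HG$. The given trivialization of $\cF\times^HG$ is a morphism $e:\A^1_K\to P$, and $w$ is the coordinate, with respect to $e$, of the $K$-point of $P/H$ defined by $\cF_0$. Since $e(0)\in P(K)$, we have $P\simeq G$. So $e$ is constant by Lemma~\ref{lm:bounded}, and therefore so is $w$.
\end{proof}

\begin{lemma}\label{lm:Kempf}
Let $G$ be an anisotropic semi-simple group over a perfect field $K$, and let $V$ be a finite-dimensional representation of $G$. Let $w\in V\otimes K[y]$ be such that $P(w)\in K$ for all $P\in K[V]^G$. Then $w\in V$.
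\end{lemma}
\begin{proof}
Assume that $w$ has degree $d>0$ and leading coefficient $v\ne0$. If $P$ is a homogeneous invariant of degree $e>0$, then $P(v)$ is the coefficient of $y^{de}$ in $P(w)$, so $P(v)=0$. Invariants separate disjoint closed $G$-stable subsets, so the closure of the orbit of $v$ contains $0$. Since $K$ is perfect, Kempf's theorem~\cite[Cor.~4.3]{Kem} gives a $K$-homomorphism $\lambda:\Gm\to G$ with $\lim_{s\to0}\lambda(s)v=0$. It is non-trivial, which contradicts anisotropy.
\end{proof}

\section{Constructing the bundles}\label{sect:gluing}
In this section and in Section~\ref{sect:chern}, $G\ne1$ is an anisotropic semi-simple $k$-group. The field $k$ is then infinite, since reductive groups over finite fields are quasi-split. We write $\A^2_k=\spec k[x,y]$.

\subsection{The gluing data}
Call a closed point $z$ of $\spec k[x]$ \emph{admissible} if its residue field $L_z$ is separable over $k$ and splits $G$. There are $|k|$ admissible points: if $k(a)$ is a finite separable splitting field, then the minimal polynomial of $a+c$ defines one for each $c\in k$.

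Let $z$ be admissible, and let $a_z\in L_z$ be the image of $x$. By separability, the substitution $x=a_z+t$ identifies the completed local ring at $z$ with $L_z[[t]]$, and the completion of $k[x,y]$ along $z\times\A^1$ with $L_z[y][[t]]$.

Choose a split maximal torus of $G_{L_z}$, and let $u_{z,1},\dots,u_{z,r}:\Ga\to G_{L_z}$ be parametrizations of all its root subgroups. They generate $G_{L_z}$, because $G$ is semi-simple. Fix distinct elements $c_0=0,c_1,\dots,c_r$ of $k$ and polynomials $p_1,\dots,p_r\in k[y]$ with $p_i(c_j)=\delta_{ij}$ for $0\le j\le r$. Set
\[
g_z(t,y)=u_{z,1}\bigl(p_1(y)/t\bigr)\cdots u_{z,r}\bigl(p_r(y)/t\bigr)\in G\bigl(L_z[y,t^{-1}]\bigr).
\]
Thus
\begin{equation}\label{eq:values}
g_z(t,0)=1,\qquad g_z(t,c_i)=u_{z,i}(1/t)\quad(1\le i\le r).
\end{equation}

Let $Z$ be a non-empty finite set of admissible points, and set $U=\A^1_k-Z$. Beauville--Laszlo gluing~\cite{BL}, in the form given for principal bundles in~\cite[Prop.~4.4]{Fed}, allows us to glue a bundle over $U\times\A^1$ to bundles over the completions along the lines $z\times\A^1$, using arbitrary isomorphisms over the punctured completions. Gluing trivial bundles, we obtain a $G$-bundle $\cE_Z$ over $\A^2_k$ with a section $\tau$ over $U\times\A^1$ and sections $\sigma_z$ over $\spec L_z[y][[t]]$ such that
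\begin{equation}\label{eq:glue}
\sigma_z=\tau g_z\quad\text{over }L_z[y][[t]][t^{-1}],\qquad z\in Z.
\end{equation}

The bundle $\cE_Z$ is generically trivial. By~\eqref{eq:values} and~\eqref{eq:glue}, the restriction of $\tau$ to $y=0$ agrees with that of $\sigma_z$ over $L_z((t))$. Since $\cE_Z$ is affine, this restriction extends across $Z$. We get a section $\tau_0$ of $\cE_Z$ over the whole line $y=0$.

\subsection{Sections of associated bundles}
Let $W$ be an affine $k$-scheme with a left action of $G$, and let $s$ be a section of $\cE_Z\times^GW$ over $\A^2_k$. Its coordinate with respect to $\tau$ is a morphism $w:U\times\A^1\to W$. Denote by
\[
w_\eta:\A^1_{k(x)}\to W,\qquad w_0:\A^1_k\to W
\]
the restriction of $w$ to the generic vertical line and the coordinate of $s|_{y=0}$ with respect to $\tau_0$.

\begin{proposition}\label{pr:fixed}
If $w_\eta$ does not depend on $y$ and $w_0$ is constant, then $w$ is constant, and its value is a $G$-fixed point of $W$.
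\end{proposition}
\begin{proof}
The first assumption gives $w(x,y)=w(x,0)$. By the second, this is a constant $v\in W(k)$. Take $z\in Z$. By~\eqref{eq:glue}, the coordinate of $s$ with respect to $\sigma_z$ is $g_z^{-1}v$, so $g_z^{-1}v\in W\bigl(L_z[y][[t]]\bigr)$. Setting $y=c_i$, we get
\[
u_{z,i}(-1/t)\,v\in W\bigl(L_z[[t]]\bigr).
\]
The value of any regular function at this point is both a polynomial in $1/t$ and a power series in $t$, so it is constant. Hence every root subgroup fixes $v$, and therefore so does $G$.
\end{proof}

\section{Reductions of the structure group}\label{sect:reductions}
\subsection{Proof of Theorem~\ref{th:family}(i)--(iii)}
The family consists of the bundles $\cE_Z$, one for each non-empty finite set $Z$ of admissible points. By Lemma~\ref{lm:LN}, $G$ is anisotropic over $k(x)$.

(i) Let $\cF$ be a reduction to a reductive subgroup $H$, trivial over $\A^2_{k_s}$. The scheme $W=G/H$ is affine by~\cite{Ric}, and $\cF$ gives a section of $\cE_Z\times^GW$. Lemma~\ref{lm:tame}, applied over $k(x)$ and over $k$, verifies the assumptions of Proposition~\ref{pr:fixed}. So $G/H$ has a fixed point, that is, $H=G$. Taking $H=1$, we see that $\cE_Z$ is non-trivial. Being trivial at the origin, it is not constant.

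(ii) Let $H\ne G$ be any subgroup. \emph{We claim that some finite-dimensional representation $V$ of $G$ contains a vector $v$ fixed by $H$ but not by $G$.} By Chevalley's theorem, $H$ is the stabilizer of a line $ke$ in a representation $V'$. It acts on this line by a character $\chi$. The reduced identity component $H_0$ of $H_{k^\perf}$ is a smooth connected subgroup of the anisotropic group $G_{k^\perf}$. A maximal torus of $H_0$ is anisotropic, so $\chi$ is trivial on it, and hence on $H_0$. Thus $\chi$ has finite image, and $\chi^m=1$ for some $m\ge1$. Set $V=(V')^{\otimes m}$ and $v=e^{\otimes m}$. Since $G$ is smooth and $H\ne G$, some geometric point of $G$ lies outside $H$. This point moves the line $ke$, so it moves $v$. The claim is proved.

Assume that $\cE_Z$ reduces to $H$. The orbit map $G/H\to V$ then gives a section of $\cE_Z\times^GV$ whose coordinates $w$ and $w_0$ take values in the orbit of $v$. In particular, $P(w_\eta)=P(w_0)=P(v)$ for every invariant polynomial $P$.

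The field $k(x)^\perf$ is the increasing union of the rational function fields $k^\perf(x^{1/q})$, where $q$ runs over the powers of the characteristic exponent. By Lemma~\ref{lm:LN}, $G$ is anisotropic over each of them, hence over $k(x)^\perf$. Lemma~\ref{lm:Kempf}, applied over $k(x)^\perf$ and over $k^\perf$, now verifies the assumptions of Proposition~\ref{pr:fixed}. So the orbit of $v$ contains a $G$-fixed point, contrary to the choice of $v$.

(iii) An automorphism of $\cE_Z$ is a section of $\cE_Z\times^GW$, where $W=G$ with the action by conjugation. Lemma~\ref{lm:bounded}, applied over $k(x)$ and over $k$, verifies the assumptions of Proposition~\ref{pr:fixed}, and the fixed points of $W$ are central.\qed

\subsection{Proof of Theorem~\ref{th:irred}}
Let $G$ be semi-simple and anisotropic over $k^\perf$. If $G=1$, there is nothing to prove. Otherwise, the pullback of $\cE_Z$ to $\A^n_k$ is generically trivial. It is irreducible, because its restriction to $\A^2_k\times\{0\}$ is.

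Now assume that the condition on $G$ fails. \emph{We claim that there is a faithfully flat homomorphism from $G$ to a totally isotropic reductive group $G'\ne1$.} If $G$ is not semi-simple, take the torus $G'=G/[G,G]$. Otherwise $G$ is isotropic over $k^{1/q}$ for some power $q$ of the characteristic exponent. The isomorphism $k^{1/q}\to k$, $a\mapsto a^q$, carries $G_{k^{1/q}}$ to the Frobenius twist $G^{(q)}$. Hence the adjoint group of $G^{(q)}$ has an isotropic $k$-simple factor $G'$. Composing the relative Frobenius $G\to G^{(q)}$ (the identity if $q=1$) with the projection to $G'$ proves the claim.

Let $H\ne G$ be the kernel of $G\to G'$. If $\cE$ is a generically trivial $G$-bundle over $\A^n_k$, then $\cE/H$ is a generically trivial $G'$-bundle. It has a section by Proposition~\ref{pr:known}(i), so $\cE$ is not irreducible.\qed

\section{Jumping lines and the second Chern class}\label{sect:chern}
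To distinguish the bundles we extend them to a projective surface, as was done for modules over the quaternions in~\cite{KPS1}. Let $S=\P^1_k\times\P^1_k\supset\A^2_k$, let $\pi:S\to\P^1_k$ be the projection given by $x$, and let $D$ be the divisor $y=\infty$. Fix a closed embedding $\rho:G\to SL(V)$.

\subsection{The canonical extension}
Let $\eta_1$ and $\eta_2$ be the generic points of the two components of $S-\A^2_k$. The completed local rings at these points are $k(x)[[1/y]]$ and $k(y)[[1/x]]$. Since $G$ is affine, Lemmas~\ref{lm:LN} and~\ref{lm:bounded} give
\begin{equation}\label{eq:boundary}
G\bigl(k(x,y)\bigr)=G(\cO_{S,\eta_i}),\qquad i=1,2.
\end{equation}

Let $\cE$ be a generically trivial $G$-bundle over $\A^2_k$, with a section over a dense open subset $B$. Let $B'$ be the complement in $S$ of the closure of $\A^2_k-B$. It contains $\eta_1$ and $\eta_2$, and $B'\cap\A^2_k=B$. Use the section to glue $\cE\times^GV$ to $V\otimes\cO_{B'}$. The result is a vector bundle on the complement of a finite subset of $S$. Its direct image on $S$ is reflexive, hence a vector bundle; denote it by $\cV(\cE)$.

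This extension of $\cE\times^GV$ is determined by its stalks at $\eta_1$ and $\eta_2$. By~\eqref{eq:boundary}, it does not depend on $B$ or on the section. Its determinant is trivial, since $\rho$ takes values in $SL(V)$. Set
\[
\cJ(\cE)=R^1\pi_*\bigl(\cV(\cE)(-D)\bigr),\qquad c(\cE)=\deg c_2\bigl(\cV(\cE)\bigr).
\]

\begin{lemma}\label{lm:RR}
The support of $\cJ(\cE)$ is a finite subset of $\A^1_k$. It consists of the points $z$ such that $\cV(\cE)$ is non-trivial on $\pi^{-1}(z)$. Moreover, $c(\cE)=\dim_kH^0\bigl(\A^1_k,\cJ(\cE)\bigr)$.
\end{lemma}
\begin{proof}
The fibers of $\pi$ are curves, so $R^1\pi_*$ commutes with base change. A vector bundle $\cV$ of degree zero on a projective line is trivial if and only if $H^1(\cV(-1))=0$. This describes the support.

By Proposition~\ref{pr:known}(iii), $\cE$ is trivial over $\A^1_{k(x)}$. So we may take $B=(\A^1_k-Z')\times\A^1$ with $Z'$ a finite set of closed points. Then $\cV(\cE)$ is trivial over $B'=(\P^1_k-Z')\times\P^1$, and the support is contained in $Z'$.

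The sheaf $\pi_*\bigl(\cV(\cE)(-D)\bigr)$ is torsion-free and generically zero, hence zero. Thus $\chi\bigl(\cV(\cE)(-D)\bigr)=-\dim_kH^0\bigl(\cJ(\cE)\bigr)$. By the Riemann--Roch theorem the left hand side equals $-c(\cE)$, because $c_1(\cV(\cE))=0$ and $\chi(\cO_S(-D))=0$.
\end{proof}

\begin{lemma}\label{lm:invariance}
For every automorphism $\varphi$ of $\A^2_k$ we have $c(\varphi^*\cE)=c(\cE)$.
\end{lemma}
\begin{proof}
By the theorem of Jung and van der Kulk~\cite{vdK}, the automorphism group is generated by the swap $(x,y)\mapsto(y,x)$ and the maps
\[
(x,y)\mapsto(ax+b,\;a'y+p(x)),\qquad a,a'\in k^\times,\ b\in k,\ p\in k[x].
\]
The swap extends to $S$ and commutes with the canonical extension, so it preserves $c$. A map of the second kind extends to an automorphism of $\A^1_k\times\P^1_k$ that preserves $D$ and covers $x\mapsto ax+b$. Over $\A^1_k\times\P^1_k$ it commutes with the canonical extension. Hence it preserves $\dim_kH^0(\A^1_k,\cJ)$, and Lemma~\ref{lm:RR} applies.
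\end{proof}

\subsection{Proof of Theorem~\ref{th:family}(iv)}
\emph{We claim that the support of $\cJ(\cE_Z)$ is $Z$.} The section $\tau$ trivializes $\cV(\cE_Z)$ over $(\P^1_k-Z)\times\P^1$, so the support is contained in $Z$.

Assume that some $z\in Z$ is not in the support. Then $\cV(\cE_Z)$ is trivial on $\pi^{-1}(z)$. By cohomology and base change, it is trivial over $U'\times\P^1$ for a neighborhood $U'$ of $z$. Comparing this trivialization with $\tau$ gives a morphism $(U'-Z)\times\P^1\to GL(V)$. It is constant along $\P^1$, so it is an element $\gamma\in GL\bigl(V\otimes k(x)\bigr)$. Comparing the same trivialization with $\sigma_z$, we get
\[
\rho(g_z)^{-1}\gamma\in GL\bigl(V\otimes L_z[y][[t]]\bigr).
\]
Set $y=0$ and then $y=c_1$. By~\eqref{eq:values}, both $\gamma$ and $\rho(u_{z,1}(1/t))^{-1}\gamma$ lie in $GL\bigl(V\otimes L_z[[t]]\bigr)$. Hence so does $\rho(u_{z,1}(1/t))$. This is impossible, as it is a non-constant polynomial in $1/t$. The claim follows.

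Thus the isomorphism class of $\cE_Z$ determines $Z$, and there are $|k|$ choices of $Z$. By Lemma~\ref{lm:RR} we have $c(\cE_Z)\ge|Z|$, so $c$ is unbounded on our family. By Lemma~\ref{lm:invariance} the family meets infinitely many orbits.\qed

\section{A proof of Theorem~\ref{th:BQ}}\label{sect:BQ}
\subsection{Cylinders over smooth varieties}
Let $G'$ be an anisotropic $k$-simple factor of the adjoint group of $G$. Let $G_1\subset G$ be the semi-simple normal subgroup for which $G_1\to G'$ is a central isogeny. Then $G_1$ is anisotropic.

The scheme $X$ is geometrically integral, so a non-constant regular function on it gives a dominant morphism $h:X\to\A^1_k$. The image of $h$ misses only finitely many points. Hence it contains a point $z$ admissible for $G_1$. Let $\cE$ be the pullback of $\cE_{\{z\}}\times^{G_1}G$ along $h\times\mathrm{Id}:X\times\A^1\to\A^2_k$. It is generically trivial, and it is trivial over $X\times\{0\}$.

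Assume that $\cE$ is trivial. Then the induced $G'$-bundle has a section. Over $\A^1_{k(X)}$ we write this section as $\tau\gamma$ with $\gamma\in G'\bigl(k(X)[y]\bigr)$. By Lemmas~\ref{lm:LN} and~\ref{lm:bounded}, $\gamma\in G'(k(X))$.

Let $A$ be the completed local ring of $X$ at a generic point of the divisor $h^{-1}(z)$. It is a discrete valuation ring, and $h$ induces an injective local homomorphism $L_z[[t]]\to A$. Restricting our section to $y=c$ and comparing it with $\sigma_z$, we get $g_z(t,c)^{-1}\gamma\in G'(A)$ for all $c\in k$. Taking $c=0$ and $c=c_1$, we see that the image of $u_{z,1}(1/t)$ lies in $G'(A)$. A central isogeny is a closed embedding on each root subgroup, so $1/t\in A$. This contradiction proves (i).

\subsection{Planes over integral domains}
We use a form of Quillen's dilation argument~\cite{Qui}; for its formulation by patching, compare~\cite[Sect.~3]{Liu}. Let $K$ be the fraction field of $R$. By (i), there is a non-trivial generically trivial $G$-bundle $\cE$ over $K[x,y]$ with a trivialization along $y=0$. Consider the ring
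\[
C=R[x]+yK[x,y]=R[x]\times_{K[x]}K[x,y].
\]
Since $K[x,y]\to K[x]$ is surjective, flat $C$-modules are equivalent to pairs of flat modules over $R[x]$ and $K[x,y]$ with an isomorphism over $K[x]$, see~\cite[Thm.~2.2]{Fer}. The equivalence respects tensor products, so it applies to $G$-bundles. Patching $\cE$ with the trivial bundle over $R[x]$, we get a $G$-bundle over $C$.

The ring $C$ is the filtered union of the rings $R[x,y/f]$ with $0\ne f\in R$, each of which is a polynomial ring in two variables over $R$. Our bundle is finitely presented, so it descends to a bundle $\cE'$ over one of them. The bundle $\cE'$ is trivial along $y/f=0$, and its base change to $K$ is $\cE$. Thus $\cE'$ is generically trivial and non-trivial. If it were a pullback from $\spec R$, restricting to the origin would show that it is trivial. This proves (ii).\qed

\end{document}
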